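\documentclass[a4paper,11pt,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Rbar}{\overline{\R^n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Size of the branch set]{Quasiregular mappings: multiplicity and the size of the branch set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{30C65, 30D35, 57M12}
\keywords{Quasiregular mappings, branch set, multiplicity, porosity, value distribution.}

\begin{abstract}
We prove a formula of Riemann--Hurwitz type, valid up to multiplicative constants, for quasiregular mappings in dimensions $n\ge3$: the multiplicity is comparable to the $(n-1)$th power of a mean reciprocal distance to the branch set. Thus the branch set of an entire $K$-quasiregular mapping determines its order of growth. Its Assouad dimension is at most $n-p_0(n,K)$ if the degree is finite, and equals $n$ otherwise. We also show that a quasimeromorphic mapping of infinite degree with a porous branch set has no deficient values.
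\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain, $n\ge2$. A continuous mapping $f\in W^{1,n}_{\loc}(\Omega,\R^n)$ is \emph{$K$-quasiregular} if
\[
|Df(x)|^n\le KJ_f(x)\quad\text{for a.e. }x\in\Omega .
\]
If the value $\infty$ is allowed, and the condition is read in M\"obius coordinates on $\Rbar$, then $f$ is \emph{$K$-quasimeromorphic}. Our mappings are always assumed to be nonconstant. By Reshetnyak's theorem they are discrete and open, so each point has a local index $i(x,f)\ge1$. The points of index at least two form the \emph{branch set} $B_f$. We write
\[
N(y,f,E)=\sum_{x\in E\cap f^{-1}(y)}i(x,f),\qquad N(f,E)=\sup_yN(y,f,E),
\]
and call $N(f,E)$ the \emph{multiplicity} of $f$ in $E$. For an entire mapping, $\deg f=N(f,\R^n)$. Our reference for the basic theory is \cite{Rickman}.

In the plane the set $B_f$ says little about the multiplicity. The functions $z$ and $e^z$ have the same branch set, and so do all the powers $z^m$, $m\ge2$. The standard examples in space behave differently. The winding mapping has degree two and branches on an $(n-2)$-plane. Zorich's analogue of the exponential function has multiplicity about $r^{n-1}$ in $B(0,r)$, and its branch set passes within a bounded distance of every point.

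Some rigidity of this kind is known for $n\ge3$. An entire quasiregular mapping without branch points is injective \cite{Zorich}. Kauranen, Luisto and Tengvall \cite{KLT} showed that its branch set cannot be compact and nonempty, even if the distortion is allowed to grow sublogarithmically. Martio, Rickman and V\"ais\"al\"a \cite[4.4]{MRV} bounded $i(x,f)$ when $B_f$ misses a cone with vertex $x$. In the opposite direction, Sarvas \cite{Sarvas} used porosity to bound the Hausdorff dimension of $B_f$ in terms of $n$, $K$ and the largest local index. Bonk and Heinonen \cite{BH} removed the dependence on the index with the help of \cite{RS}. For related results see \cite{MSV,OR,GW}.

Our motivation is a pair of problems from Heinonen's ICM address \cite[Sections 3 and 7]{Heinonen}, the first of which also motivates \cite{KLT}:
\begin{flushleft}
\emph{What is the geometry of the allowable branch sets? What effect does branching have on value distribution?}
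\end{flushleft}
We show that the size of the branch set and the multiplicity determine each other. To measure size, let $E\subset\R^n$, let $p>0$, and for a ball $B$ of radius $r$ and an open set $U$ put
\[
d_p(E,B)=1+\biggl(\frac1{|B|}\int_B\Bigl(\frac r{\dist(x,E)}\Bigr)^pdx\biggr)^{1/p},\qquad
D_p(E,U)=\sup_{B\subset U}d_p(E,B).
\]
Here $\dist(x,\emptyset)=\infty$. Roughly, $1/d_p(E,B)$ is the typical relative size of a gap of $E$ in $B$.

\begin{theorem}\label{thm:Main}
Let $n\ge3$ and $K\ge1$. There is $p_0=p_0(n,K)>0$ with the following property. If $0<p\le p_0$, if $f\colon\Omega\to\R^n$ is $K$-quasiregular, and if $B$ is a ball with $2B\subset\Omega$, then
\begin{align}
N(f,B)&\le C\,D_p(B_f,2B)^{n-1},\label{eq:lower}\\
D_p(B_f,B)^{n-1}&\le C\,N(f,2B),\label{eq:upper}
\end{align}
where $C=C(n,K,p)$. In particular, if $\Omega=\R^n$, then
\[
C^{-1}D_p(B_f,\R^n)^{n-1}\le\deg f\le C\,D_p(B_f,\R^n)^{n-1},
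\]
whether the degree is finite or infinite.
\end{theorem}

The quantity $D_p$ involves only the set $B_f$, with no weights attached to its points. A first consequence is a dichotomy for the Assouad dimension $\dim_A$.

\begin{corollary}\label{cor:dichotomy}
Let $f\colon\R^n\to\R^n$ be $K$-quasiregular, $n\ge3$. Then $f$ has finite degree if and only if $B_f$ is porous. If the degree is finite, then $\dim_AB_f\le n-p_0$. If it is infinite, then $\dim_AB_f=n$.
\end{corollary}

So the branch set of a mapping of transcendental type is far more than unbounded: there are balls in which it is arbitrarily dense. The next corollary reads the local index and the growth from the branch set. Recall that the order of an entire mapping is
\[
\rho(f)=(n-1)\limsup_{r\to\infty}\frac{\log\log M(r)}{\log r},\qquad M(r)=\max_{|x|\le r}|f(x)|,
\]
and that the lower order is the corresponding lower limit.

\begin{corollary}\label{cor:order}
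Let $f\colon\Omega\to\R^n$ be $K$-quasiregular, $n\ge3$, and let $0<p\le p_0$.
\begin{itemize}
\item[(i)] For $x\in\Omega$ and all small $r$, the numbers $i(x,f)$ and $d_p(B_f,B(x,r))^{n-1}$ are comparable, with constants depending only on $n,K,p$. If $f$ is entire of finite degree, the same holds for $\deg f$ and all large $r$.
\item[(ii)] If $f$ is entire, then
\[
\rho(f)=(n-1)\limsup_{r\to\infty}\frac{\log D_p(B_f,B(0,r))}{\log r},
\]
and the lower order is the corresponding lower limit. In particular, entire quasiregular mappings with the same branch set have the same order and lower order.
\end{itemize}
\end{corollary}

The argument of \cite{KLT} rests on the removability of isolated singularities near which there is no branching; see \cite{AM} and \cite[Theorem 3.15]{MRV}. For mappings without poles, porosity is enough.

\begin{corollary}\label{cor:singularity}
Let $f\colon B(0,1)\setminus\{0\}\to\R^n$ be quasiregular, $n\ge3$. If $B_f$ is porous, then $f$ has a limit in $\Rbar$ at the origin.
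\end{corollary}

The harder half of Theorem \ref{thm:Main} is \eqref{eq:upper}. We prove it in a stronger form. Let $\iota_f(x)$ be the supremum of the radii of the balls in $\Omega$ centered at $x$ on which $f$ is injective, with $\iota_f=0$ on $B_f$. Clearly $\iota_f(x)\le\dist(x,B_f)$.

\begin{theorem}\label{thm:injectivity}
Let $n\ge2$ and $K\ge1$. There are $p_0>0$ and $C$, depending only on $n$ and $K$, such that for every $K$-quasiregular $f\colon\Omega\to\R^n$ and every ball $B$ of radius $r$ with $2B\subset\Omega$,
\[
\biggl(\frac1{|B|}\int_B\Bigl(\frac r{\iota_f(x)}\Bigr)^{p_0}dx\biggr)^{1/p_0}\le C\,N(f,2B)^{1/(n-1)} .
\]
Every compact subset of $B_f$ has Assouad dimension at most $n-p_0$.
\end{theorem}

Thus a mapping of multiplicity $m$ is injective on most balls of relative radius $c\,m^{-1/(n-1)}$. For $n\ge3$ this scale is optimal by Corollary \ref{cor:order}(i), since there are mappings of arbitrarily large finite degree with a fixed $K$ \cite{Mayer}. The last assertion strengthens the theorem of Bonk and Heinonen from Hausdorff to Assouad dimension. The exponent $p_0$ has to depend on $K$, by the examples in \cite{GV}.

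Inequality \eqref{eq:lower} comes from a result which allows poles. It says that two values can be taken unequally often only if the branch set is large.

\begin{theorem}\label{thm:values}
Let $f\colon\Omega\to\Rbar$ be $K$-quasimeromorphic, $n\ge3$. Let $B$ be a ball of radius $r$ with $3B\subset\Omega$, let $1<\lambda\le2$ and $0<t\le1$, and put
\[
V=\frac{|\{x\in\lambda B:\dist(x,B_f)<tr\}|}{|B|}.
\]
Then for all $a,b\in\Rbar$,
\[
N(a,f,B)\le N(b,f,\lambda B)+\frac{C(n,K)}{\lambda-1}\Bigl(t^{1-n}+N(f,\lambda B)\,V^{1/(2n-1)}\Bigr).
\]
\end{theorem}

Let $A(r)$ be the spherical average of $N(a,f,B(0,r))$ over $a\in\Rbar$.

\begin{corollary}\label{cor:defects}
Let $f\colon\R^n\to\Rbar$ be quasimeromorphic of infinite degree, $n\ge3$, and suppose that $B_f$ is porous. Then there are $\gamma>0$, $C>0$ and a set $E\subset[1,\infty)$ of finite logarithmic measure such that
\[
\sup_{a\in\Rbar}|N(a,f,B(0,r))-A(r)|\le C\,A(r)^{1-\gamma}\quad\text{for }r\in[1,\infty)\setminus E .
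\]
\end{corollary}

The exponential function shows that Theorems \ref{thm:Main} and \ref{thm:values} fail in the plane.

The proofs compare the gradient of $\log|f-y|$ with the multiplicity, in the spirit of the potential theoretic method of Eremenko and Lewis \cite{EL}. If $y$ is taken $m$ times in the unit ball, this gradient has size $m^{1/(n-1)}$ on a definite portion of a suitable ball, and $f$ cannot be injective at much larger scales than $m^{-1/(n-1)}$ there. For the converse we show that on this portion the single value $y$ controls the local multiplicity of \emph{all} values, and we iterate on the remainder. Following the decay of a growth index through subcubes is familiar from the study of nodal sets \cite{DF,Logunov}.

\section{Preliminaries}

\subsection{Notation}
Balls are open. Unless another radius is named, $B$ has radius $r$, and $\lambda B$ is the concentric ball of radius $\lambda r$. For $p>0$ we use the normalized means
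\[
\norm{h}_{p,B}=\biggl(\frac1{|B|}\int_B|h|^p\biggr)^{1/p}.
\]
Constants $C$ and $c$ are positive and depend only on $n$ and $K$, unless we say otherwise. We fix
\[
q=n-\tfrac12,\qquad\kappa=1-\frac{n-1}q=\frac1{2n-1},
\]
and abbreviate $\mu(E)=N(f,E)^{1/(n-1)}$.

\subsection{Multiplicity and local injectivity}
The following facts can be found in \cite[Chapters I--III and VI]{Rickman}. The set function $N(f,\cdot)$ is monotone, subadditive, and finite on compact subsets of $\Omega$. We have $N(f,B)=1$ exactly when $f$ is injective on $B$, and $N(f,B(x,r))=i(x,f)$ for all small $r$. If $\eta$ is continuous with compact support in $\Omega$, then
\[
f_*\eta(z)=\sum_{x\in f^{-1}(z)}i(x,f)\eta(x)
\]
is continuous on $\Rbar$. The change of variables formula holds for $f$, and $|f(B_f)|=0$. A bounded sequence of $K$-quasiregular mappings has a subsequence converging locally uniformly to a $K$-quasiregular mapping or a constant.

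The assumption $n\ge3$ enters only through the next theorem. It is due to Martio, Rickman and V\"ais\"al\"a \cite{MRV} for mappings into $\R^n$, and to Martio and Srebro \cite{MS} for mappings into $\Rbar$.

\begin{theorem}\label{thm:MRV}
Let $n\ge3$. There is $\psi=\psi(n,K)\in(0,1)$ such that every locally injective $K$-quasimeromorphic mapping of a ball $B$ is injective on $\psi B$.
\end{theorem}

\subsection{Porosity}
A set $E\subset\R^n$ is \emph{porous} if there is $\sigma>0$ such that every ball of radius $r$ contains a ball of radius $\sigma r$ disjoint from $E$. Its \emph{Assouad dimension} is the infimum of the $s$ for which each $E\cap B(x,r)$ can be covered by $C_{E,s}\,t^{-s}$ balls of radius $tr$, for $0<t\le1$. A set is porous if and only if $\dim_AE<n$ \cite[Theorem 5.2]{Luukkainen}. By comparing volumes, the condition
\begin{equation}\label{eq:porous}
|\{x\in B:\dist(x,E)<tr\}|\le C_E\,t^\alpha|B|\quad\text{for all $B$ and }0<t\le1
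\end{equation}
implies $\dim_AE\le n-\alpha$, and every porous set satisfies it for some $\alpha\in(0,1]$. If \eqref{eq:porous} holds, then $D_p(E,\R^n)<\infty$ for $p<\alpha$.

\subsection{Logarithmic potentials}
Let $f\colon\Omega\to\Rbar$ be $K$-quasimeromorphic, $n\ge2$. For $y\in\R^n$ put $u_y=\log|f-y|$. The distortion inequality gives
\begin{equation}\label{eq:gradient}
|\nabla u_y|\le\frac{|Df|}{|f-y|}\le K|\nabla u_y|\quad\text{a.e.}
\end{equation}
The lemmas of this subsection are variants of standard estimates. We prove them in the form we need.

\begin{lemma}\label{lem:argument}
If $\eta$ is Lipschitz with compact support in $\Omega$, then
\[
|f_*\eta(y)-f_*\eta(\infty)|\le C\int_\Omega|\nabla\eta|\,|\nabla u_y|^{n-1}.
\]
\end{lemma}

\begin{proof}
Assume $y=0$. Let $\omega$ be the pullback of the area form of the unit sphere under $z\mapsto z/|z|$. Choose a smooth $\chi\colon\R\to[0,1]$ which vanishes outside $[-k-1,k+1]$, equals $1$ on $[-k,k]$, and is monotone on the two remaining intervals. The form $\omega_k=\chi(\log|z|)\omega$ is smooth with compact support, and $d\omega_k=\chi'(\log|z|)|z|^{-n}dz$. Change of variables and integration by parts give
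\[
\int_{\R^n}\chi'(\log|z|)\,f_*\eta(z)\,\frac{dz}{|z|^n}=\int_\Omega\eta\,f^*d\omega_k=-\int_\Omega d\eta\wedge f^*\omega_k .
\]
By \eqref{eq:gradient}, $|f^*\omega_k|\le C|\nabla u_0|^{n-1}$. As $k\to\infty$, the left side tends to $f_*\eta(0)-f_*\eta(\infty)$ times the area of the unit sphere.
\end{proof}

The next proof uses the truncation method of Boccardo and Gallou\"et \cite{BG}.

\begin{lemma}\label{lem:valence}
If $B\subset\Omega$ and $N(f,B)<\infty$, then $u_y\in W^{1,q}(B)$ and
\[
r\norm{\nabla u_y}_{q,B}\le C\mu(B)\quad\text{for all }y\in\R^n .
\]
\end{lemma}

\begin{proof}
Assume $r=1$. Let $\mu=\mu(B)$, let $t_0$ be a median of $u_y$ on $B$, and put $w=(u_y-t_0)/\mu$. By \eqref{eq:gradient} and change of variables, for $k>0$,
\[
\int_{B\cap\{|w|<k\}}|\nabla w|^n\le\frac{K\,N(f,B)}{\mu^n}\int_{\{|\log|z|-t_0|<k\mu\}}\frac{dz}{|z|^n}\le Ck .
\]
The truncation of $w$ at $\pm k$ lies in $W^{1,n}(B)$ and has median zero. By the Sobolev--Poincar\'e inequality its $L^{4n}$-norm is at most $Ck^{1/n}$. Hence $|B\cap\{|w|\ge k\}|\le Ck^{-4(n-1)}$. We apply H\"older's inequality on $\{|w|<1\}$ and on the sets $\{2^j\le|w|<2^{j+1}\}$, and obtain
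\[
\int_B|\nabla w|^q\le C+C\sum_{j\ge0}2^{jq/n}\,2^{-2j(n-1)/n}\le C .
\]
The truncations therefore converge to $w$ in $W^{1,q}(B)$.
\end{proof}

In the rest of this section $f$ is quasiregular, and $M_y(B)=\sup_B|f-y|$.

\begin{lemma}\label{lem:growth}
\begin{itemize}
\item[(a)] If $16B\subset\Omega$ and $N(f,16B)<\infty$, then
\[
\log\frac{M_y(8B)}{M_y(B)}\le Cr\norm{\nabla u_y}_{q,16B}.
\]
\item[(b)] If $8B\subset\Omega$ and $M_y(8B)<\infty$, then
\[
N(y,f,B)\le\frac Cr\int_{2B}|\nabla u_y|^{n-1}\le C\Bigl(\log\frac{M_y(8B)}{M_y(B)}\Bigr)^{n-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Assume $B=B(0,1)$.

(a) Let $a\le\log M_y(B)$ be the mean of $u_y$ on $B$, and put $G=\norm{\nabla u_y}_{q,16B}$. By the Poincar\'e inequality, $u_y-a$ has norm at most $CG$ in $W^{1,q}(16B)$. Hence it has norm at most $CG$ in $W^{1,q}(S)$ for some sphere $S=\partial B(0,t)$, $8<t<16$, which misses $f^{-1}(y)$. As $q>n-1$, Morrey's inequality on $S$ gives $u_y\le a+CG$ on $S$. Since $f$ is open, $\log M_y(8B)\le\max_Su_y$.

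(b) The first inequality is Lemma \ref{lem:argument} for a cutoff function. Put $v=\log M_y(8B)-u_y$ and $v_k=\min\{v,k\}+1/k$. Then $v_k$ is a positive supersolution in $8B$ of an equation of $n$-Laplace type whose structure constants depend only on $n$ and $K$ \cite[Chapter 14]{HKM}. The logarithmic Caccioppoli inequality and the weak Harnack inequality \cite[Chapter 3]{HKM} state that
\[
\int_{2B}|\nabla\log v_k|^n\le C\qquad\text{and}\qquad\norm{v_k}_{n(n-1),2B}\le C\inf_Bv_k .
\]
H\"older's inequality gives $\int_{2B}|\nabla v_k|^{n-1}\le C(\inf_Bv_k)^{n-1}$. Let $k\to\infty$.
\end{proof}

We call a ball $B\subset\Omega$ \emph{$y$-active} if
\[
\dist(y,f(B))\le\diam f(B).
\]
A ball in $\Omega$ which contains a $y$-active ball is $y$-active. On such balls the value $y$ controls all other values.

\begin{lemma}\label{lem:active}
If $B$ is $y$-active, $16B\subset\Omega$ and $N(f,16B)<\infty$, then
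\[
\mu(B)\le C\log\frac{8M_y(8B)}{M_y(B)}\le C\bigl(1+r\norm{\nabla u_y}_{q,16B}\bigr).
\]
\end{lemma}

\begin{proof}
For $z\in f(B)$ we have $M_z(8B)\le\diam f(8B)\le2M_y(8B)$. Since $B$ is $y$-active, also $M_z(B)\ge\frac12\diam f(B)\ge\frac14M_y(B)$. Apply Lemma \ref{lem:growth}(b) to $z$, and then Lemma \ref{lem:growth}(a) to $y$.
\end{proof}

Finally we need a qualitative fact of the kind used in \cite{Sarvas,MSV,BH}.

\begin{lemma}\label{lem:compact}
For each $M\ge1$ there is $\sigma=\sigma(n,K,M)>0$ such that, if $B\subset\Omega$ and $\mu(B)\le M$, then $f$ is injective on some ball of radius $\sigma r$ in $B$.
\end{lemma}

\begin{proof}
Otherwise there are $K$-quasiregular mappings $f_j$ of $B(0,16)$, of multiplicity at most $M^{n-1}$, which are injective on no ball of radius $1/j$. Normalize them by $f_j(0)=0$ and $\max_{|x|\le1}|f_j|=1$. By Lemmas \ref{lem:valence} and \ref{lem:growth}(a) they are uniformly bounded on $B(0,8)$. A subsequence converges locally uniformly there to a quasiregular mapping $f$, which is nonconstant by the normalization. Choose a ball $\Delta$ with $3\Delta\subset B(0,8)$ and $f$ injective on $3\Delta$. For large $j$, the degree of $f_j|_{2\Delta}$ at each point of $f_j(\Delta)$ equals that of $f|_{2\Delta}$, which is one. So $f_j$ is injective on $\Delta$, a contradiction.
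\end{proof}

\section{Proof of Theorem \ref{thm:values} and of \eqref{eq:lower}}\label{sec:lower}

Let $f$ be $K$-quasimeromorphic, $y\in\R^n$ and $s>0$. We say that a point $x$ is \emph{$(y,s)$-flat} if $B(x,s)\subset\Omega$ and
\[
\int_{B(x,s)}|\nabla u_y|^{n-1}\le A_0s ,
\]
where $A_0=A_0(n,K)$ is fixed by the following lemma.

\begin{lemma}\label{lem:flat}
If $A_0$ is large enough, then $x$ is $(y,s)$-flat in both of these cases:
\begin{itemize}
\item[(a)] $B(x,s)\subset\Omega$ and $f$ is injective on $B(x,s)$;
\item[(b)] $f$ is quasiregular, $B(x,4s)\subset\Omega$, and $B(x,4s)$ is not $y$-active.
\end{itemize}
\end{lemma}

\begin{proof}
Case (a) follows from Lemma \ref{lem:valence}. In case (b) we have $M_y(B(x,4s))\le2M_y(B(x,s/2))$, and we apply Lemma \ref{lem:growth}(b) to $B(x,s/2)$.
\end{proof}

The next proposition is used for both inequalities of Theorem \ref{thm:Main}.

\begin{proposition}\label{prop:flat}
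Let $n\ge2$, $3B\subset\Omega$, $1<\lambda\le2$ and $0<s\le r$. Let $W$ be the set of points of $\lambda B$ which are not $(y,s)$-flat. Then
\[
N(y,f,B)-N(\infty,f,\lambda B)\le\frac C{\lambda-1}\biggl(\Bigl(\frac rs\Bigr)^{n-1}+N(f,\lambda B)\Bigl(\frac{|W|}{|B|}\Bigr)^\kappa\biggr).
\]
\end{proposition}

\begin{proof}
Take $0\le\eta\le1$ with $\eta=1$ on $B$, $\eta=0$ outside $\lambda B$, and $|\nabla\eta|\le1/((\lambda-1)r)$. By Lemma \ref{lem:argument} the left side is at most
\[
\frac C{(\lambda-1)r}\int_{\lambda B}|\nabla u_y|^{n-1}.
\]
The set $\lambda B\setminus W$ is covered by at most $C(r/s)^n$ balls of radius $s$ centered at flat points. It thus contributes at most $Cr(r/s)^{n-1}$ to the integral. By H\"older's inequality and Lemma \ref{lem:valence},
\[
\int_W|\nabla u_y|^{n-1}\le\norm{\nabla u_y}_{q,\lambda B}^{n-1}\,|\lambda B|^{1-\kappa}|W|^\kappa\le Cr\,N(f,\lambda B)\Bigl(\frac{|W|}{|B|}\Bigr)^\kappa.\qedhere
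\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}]
We may assume $a\ne b$. After composing $f$ with a sense-preserving M\"obius transformation we may also assume $b=\infty$. Put $s=\psi tr$. If $x\in\lambda B$ and $\dist(x,B_f)\ge tr$, then $f$ is locally injective on $B(x,tr)\subset3B$. By Theorem \ref{thm:MRV} it is injective on $B(x,s)$, so $x$ is $(a,s)$-flat. Hence $|W|\le V|B|$ in Proposition \ref{prop:flat}, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:doubling}
Let $f$ be $K$-quasiregular, $n\ge3$, and let $p>0$. If $3B\subset\Omega$ and $N(f,2B)\le\Lambda N(f,B)$, then
\[
\mu(B)\le C(n,K,p,\Lambda)\,d_p(B_f,2B).
\]
\end{lemma}

\begin{proof}
Let $m=N(f,B)=N(a,f,B)$, and put $t=T/\mu(B)$ with a constant $T=T(n,K)$ to be chosen. If $t>1$, the claim holds because $d_p\ge1$. Otherwise Theorem \ref{thm:values}, with $b=\infty$ and $\lambda=2$, gives
\[
m\le C\bigl(T^{1-n}m+\Lambda mV^\kappa\bigr).
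\]
Choose $T$ so that $CT^{1-n}\le\frac12$. Then $V\ge(2C\Lambda)^{-1/\kappa}$, while $d_p(B_f,2B)\ge(2^{-n}V)^{1/p}/t$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
We prove the inequality for every $p>0$. A ball to which Lemma \ref{lem:doubling} applies is found by the maximization familiar from Bloch's theorem. For $x\in B^*=\frac32B$ put
\[
t(x)=\tfrac18\dist(x,\partial B^*),\qquad\Delta_x=B(x,t(x)).
\]
The function $t(x)N(f,\Delta_x)$ is bounded on $B^*$. Choose $a\in B^*$ at which it is at least half of its supremum. Then
\begin{equation}\label{eq:selection}
N(f,\Delta_x)\le6N(f,\Delta_a)\quad\text{whenever }t(x)\ge t(a)/3 .
\end{equation}
For $x\in B$ we have $t(x)\ge r/16\ge t(a)/3$, and for $x\in2\Delta_a$ we have $t(x)\ge3t(a)/4$. So each of the balls $B$ and $2\Delta_a$ is covered by $C(n)$ balls $\Delta_x$ satisfying \eqref{eq:selection}. By subadditivity,
\[
N(f,B)\le C(n)N(f,\Delta_a)\qquad\text{and}\qquad N(f,2\Delta_a)\le C(n)N(f,\Delta_a).
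\]
Since $3\Delta_a\subset2B$, Lemma \ref{lem:doubling} applied to $\Delta_a$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:injectivity} and of \eqref{eq:upper}}\label{sec:upper}

In this section $f$ is $K$-quasiregular and $n\ge2$. Cubes are half-open, and \emph{subcube} means dyadic subcube. To a cube $Q$ with center $x_Q$ and diameter $d_Q$ we attach the balls
\[
Q^+=B(x_Q,d_Q),\qquad Q^-=B\bigl(x_Q,d_Q/(4\sqrt n)\bigr).
\]
We consider only cubes with $\overline{Q^+}\subset\Omega$. Note that $2Q^-\subset Q$, and that $B(x,d_Q/2)\subset Q^+$ for $x\in Q$. If $R$ is a subcube of $Q$, then $R^+\subset Q^+$. If moreover $d_R\le d_Q/32$, then $16R^+\subset Q^+$.

The quantity we follow through the scales is
\[
h(Q)=\frac{\mu(Q^+)}{d_Q}.
\]
For a subcube $R$ of $Q$ we have
\begin{equation}\label{eq:trivial}
h(R)\le\frac{d_Q}{d_R}\,h(Q).
\end{equation}
We call $Q$ \emph{good} if $f$ is injective on $Q^+$. In that case
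\begin{equation}\label{eq:good}
1/\iota_f\le2h(Q)\quad\text{on }Q .
\end{equation}

\begin{proposition}\label{prop:step}
For each $0<\eps<1$ there are $L\ge1$ and $\theta\in(0,1)$, depending only on $n,K,\eps$, with the following property. If $\mu(Q^-)\ge\eps\mu(Q^+)$, then $Q$ has a finite partition into subcubes $R$ such that $h(R)\le Lh(Q)$ for all of them, and the good ones have total measure at least $\theta|Q|$.
\end{proposition}

\begin{proof}
Constants in this proof may also depend on $\eps$.

\emph{Step 1.} We find constants $M,L_1,\theta_1$ and a family $\mathcal P$ of subcubes of $Q$, all of one generation and of total measure at least $\theta_1|Q|$, such that every $P\in\mathcal P$ satisfies
\begin{equation}\label{eq:family}
\mu(P^+)\le M,\qquad h(R)\le L_1h(Q)\ \text{ for all subcubes $R$ with }P\subset R\subset Q .
\end{equation}

Let $r_0$ be the radius of $Q^-$ and let $\mu_0=\mu(Q^-)$. Choose $y$ with $N(y,f,Q^-)=\mu_0^{n-1}$. Put $s=Tr_0/\mu_0$, where $T=T(n,K)\ge1$ is fixed below. If $\mu_0<2T$, then $\mu(Q^+)\le2T/\eps$ and we may take $\mathcal P=\{Q\}$. So assume $\mu_0\ge2T$. Then $s\le r_0$ and $8s\le d_Q$.

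Let $W$ be the set of points of $2Q^-$ which are not $(y,s)$-flat. As $f$ has no poles, Proposition \ref{prop:flat} gives
\[
\mu_0^{n-1}\le C_0\Bigl(T^{1-n}+\eps^{1-n}\bigl(|W|/|Q^-|\bigr)^\kappa\Bigr)\mu_0^{n-1},\qquad C_0=C_0(n,K).
\]
Fix $T$ so that $C_0T^{1-n}\le\frac12$. Then $|W|\ge2\theta_1|Q|$ for a constant $\theta_1>0$. By Lemma \ref{lem:flat}(b), the ball $B(x,4s)$ is $y$-active for each $x\in W$.

Lemma \ref{lem:valence} gives $\int_{Q^+}|\nabla u_y|^q\le Ch(Q)^q|Q|$. By the weak type inequality for the uncentered maximal function, there are a constant $L_0$ and a set $W'\subset W$ with $|W'|\ge\theta_1|Q|$ such that
\begin{equation}\label{eq:maximal}
\norm{\nabla u_y}_{q,\Delta}\le L_0h(Q)\quad\text{for every ball $\Delta\subset Q^+$ which meets }W'.
\end{equation}
Let $d\in[8s,16s)$ be the diameter of one generation of subcubes of $Q$, and let $\mathcal P$ consist of the cubes of this generation which meet $W'$. Their total measure is at least $\theta_1|Q|$.

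Let $P\in\mathcal P$, $x\in P\cap W'$ and $P\subset R\subset Q$. If $d_R>d_Q/32$, then $h(R)\le32h(Q)$ by \eqref{eq:trivial}. Otherwise $x\in16R^+\subset Q^+$. The ball $R^+$ contains $B(x,4s)$ and is therefore $y$-active. Lemma \ref{lem:active} and \eqref{eq:maximal} yield
\[
h(R)\le C\Bigl(\frac1{d_R}+L_0h(Q)\Bigr).
\]
Here $1/d_R\le1/(8s)\le\mu_0/(8r_0)\le\sqrt n\,h(Q)$. This proves the second part of \eqref{eq:family}. Taking $R=P$ we get the first part:
\[
\mu(P^+)=d\,h(P)\le16sL_1h(Q)=16TL_1\,\frac{r_0}{d_Q}\,\frac{\mu(Q^+)}{\mu_0}\le\frac{4TL_1}\eps .
\]

\emph{Step 2.} Apply Lemma \ref{lem:compact} to the ball inscribed in $P\in\mathcal P$. It follows that, for some $k=k(n,K,M)$, each $P$ has a good subcube $G_P$ of diameter $2^{-k}d_P$. By \eqref{eq:trivial} and \eqref{eq:family}, every subcube of $Q$ which contains some $G_P$ has $h\le2^kL_1h(Q)$.

The cubes $G_P$, together with the maximal subcubes of $Q$ disjoint from all of them, form a finite partition of $Q$. The parent of each of these maximal cubes contains some $G_P$. So the proposition holds with $L=2^{k+1}L_1$ and $\theta=2^{-kn}\theta_1$.
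\end{proof}

If the hypothesis of Proposition \ref{prop:step} fails, then $h$ drops sharply near the center of $Q$. For a small enough exponent, either alternative produces a contraction.

\begin{proof}[Proof of Theorem \ref{thm:injectivity}]
Fix an integer $j$ with $2^j\ge6\sqrt n$, and put $\delta=2^{-jn}$ and $\eps=2^{-2j/\delta}$. Let $L$ and $\theta$ be given by Proposition \ref{prop:step} for this $\eps$. Consider
\[
\beta_1(p)=(1-\theta)L^p,\qquad\beta_2(p)=2^{jp}\bigl(1-\delta+\delta\eps^p\bigr).
\]
We have $\beta_1(0)<1$, $\beta_2(0)=1$ and $\beta_2'(0)=-j\log2<0$. So we can fix $p=p_0\in(0,1)$ with $\beta=\max\{\beta_1(p),\beta_2(p)\}<1$.

Let $Q_0$ be a cube and $\tau>0$. For the subcubes $Q$ of $Q_0$ put
\[
I(Q)=\frac1{|Q|}\int_Q(\iota_f+\tau)^{-p},\qquad S=\sup_Q\frac{I(Q)}{h(Q)^p}.
\]
Since $h(Q)\ge1/d_{Q_0}$, the number $S$ is finite.

If $\mu(Q^-)\ge\eps\mu(Q^+)$, we use the partition of Proposition \ref{prop:step}. Applying \eqref{eq:good} on its good cubes and the definition of $S$ on the others, we get
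\[
I(Q)\le\bigl((2L)^p+\beta_1(p)S\bigr)h(Q)^p .
\]
If $\mu(Q^-)<\eps\mu(Q^+)$, we divide $Q$ into its $1/\delta$ subcubes $R$ of generation $j$. They all satisfy $h(R)\le2^jh(Q)$. The one containing $x_Q$ has $R^+\subset Q^-$, and hence $h(R)\le2^j\eps h(Q)$. Thus
\[
I(Q)\le\beta_2(p)\,S\,h(Q)^p .
\]
Together these give $S\le(2L)^p+\beta S$, so $S\le(2L)^p/(1-\beta)$. Letting $\tau\to0$, we obtain
\[
\frac1{|Q_0|}\int_{Q_0}\iota_f^{-p}\le C\,h(Q_0)^p .
\]
The ball $B$ is covered by $C(n)$ cubes $Q_0$ of diameter $r/2$ which meet $B$. They satisfy $Q_0^+\subset\frac74B$ and $h(Q_0)\le2\mu(2B)/r$. This proves the inequality of the theorem.

By Chebyshev's inequality,
\begin{equation}\label{eq:volume}
|\{x\in B:\dist(x,B_f)<tr\}|\le C\bigl(t\,\mu(2B)\bigr)^{p_0}|B| .
\end{equation}
If $E\subset B_f$ is compact, then $\mu(2B)$ is bounded over all sufficiently small balls $B$ centered on $E$. Comparing volumes in \eqref{eq:volume} gives $\dim_AE\le n-p_0$.
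\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
If $\Delta\subset B$ is a ball, then $2\Delta\subset2B$. For $p\le p_0$, Theorem \ref{thm:injectivity} gives $d_p(B_f,\Delta)\le d_{p_0}(B_f,\Delta)\le C\mu(2B)$.
\end{proof}

The statement on entire mappings in Theorem \ref{thm:Main} follows by letting the radius of $B$ tend to infinity.

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
If the degree is finite, then \eqref{eq:volume} shows that $B_f$ satisfies \eqref{eq:porous} with $\alpha=p_0$. So $\dim_AB_f\le n-p_0$, and $B_f$ is porous. If $\dim_AB_f<n$, that is, if $B_f$ is porous, then $D_p(B_f,\R^n)<\infty$ for small $p$. The degree is then finite by \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
(i) In both situations $N(f,B(x,r/2))=N(f,B(x,2r))$, and the common value is $i(x,f)$ or $\deg f$, respectively. Apply Lemma \ref{lem:doubling} to $B(x,r/2)$ and Theorem \ref{thm:injectivity} to $B(x,r)$.

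(ii) Write $D(r)=D_p(B_f,B(0,r))$. By Liouville's theorem $f$ is unbounded, so $B(0,r)$ is $0$-active for large $r$. Inequality \eqref{eq:upper} and Lemma \ref{lem:active} give
\[
D(r)\le C\mu(B(0,2r))\le C\log M(16r)\quad\text{for large }r .
\]
Conversely, Lemmas \ref{lem:growth}(a) and \ref{lem:valence} and inequality \eqref{eq:lower} give
\[
\log\frac{M(8r)}{M(r)}\le C\mu(B(0,16r))\le CD(32r).
\]
Summing over the radii $r,r/8,r/8^2,\dots$ that exceed one, we find $\log M(8r)\le CD(32r)\log r$ for large $r$. The two estimates imply the formulas for the order and the lower order. For two mappings we use a common $K$ and a common $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:singularity}]
For small $p$ we have $D_p(B_f,\R^n)<\infty$. By \eqref{eq:lower} there is $m$ such that $N(f,B(x,|x|/4))\le m$ whenever $0<|x|\le\frac12$. Covering annuli by such balls, we get from Lemma \ref{lem:valence}
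\[
\int_{\{t<|x|<2t\}}|\nabla u_y|^{n-1}\le Cmt\quad\text{for all $y\in\R^n$ and }0<t\le\tfrac14 .
\]
For $t<\frac18$, apply Lemma \ref{lem:argument} to the piecewise linear radial function which equals $1$ for $2t\le|x|\le\frac14$ and vanishes for $|x|\le t$ and $|x|\ge\frac12$. Letting $t\to0$, we see that every value is taken at most $Cm$ times in $\{0<|x|<\frac14\}$. So any finite set of values is omitted near the origin. By Rickman's big Picard theorem \cite[Theorem IV.2.27]{Rickman}, a $K$-quasimeromorphic mapping which omits sufficiently many values near an isolated singularity has a limit there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:defects}]
Constants may now depend on $f$. Let $B_f$ satisfy \eqref{eq:porous} with $\alpha\in(0,1]$, and put $\gamma=\alpha\kappa/(3n)$. Write $m(r)=N(f,B(0,r))$ and $\lambda(r)=\exp(m(r)^{-2\gamma})$. The function $m$ is nondecreasing and tends to infinity. Let $E$ be the set of $r\ge1$ for which
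\[
m\bigl(r/\lambda(r)\bigr)<m(r)-m(r)^{1-\gamma}.
\]
As in Borel's growth lemma, $E$ has finite logarithmic measure. Indeed, let $E_k=\{r\in E:2^k\le m(r)<2^{k+1}\}$. If $r<r'$ lie in $E_k$ and $\log(r'/r)\ge2^{-2\gamma k}$, then $m(r')-m(r)>2^{(1-\gamma)k}$. So a subset of $E_k$ with this separation has at most $2^{\gamma k}+1$ points. The logarithmic measure of $E_k$ is therefore at most $4\cdot2^{-\gamma k}$.

Let $r\notin E$ be large, and write $m=m(r)$ and $\lambda=\lambda(r)\le2$. Apply Theorem \ref{thm:values} to $B=B(0,r/\lambda)$, with $t=m^{-1/n}$ and with $a$ a value taken $m(r/\lambda)$ times in $B$. Since $V\le Ct^\alpha$ and $\lambda-1\ge m^{-2\gamma}$, every $b\in\Rbar$ satisfies
\begin{align*}
m\ge N(b,f,B(0,r))&\ge m-m^{1-\gamma}-Cm^{2\gamma}\bigl(m^{1-1/n}+m^{1-\alpha\kappa/n}\bigr)\\
&\ge m-Cm^{1-\gamma}.
\end{align*}
The average $A(r)$ obeys the same bounds. The claim follows after adding a bounded interval to $E$.
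\end{proof}

\section{Final remarks}

The theorem of \cite{KLT} tolerates distortion growing like $o(\log|x|)$. Corollary \ref{cor:dichotomy} tolerates no growth at all. To see this, let $\Phi\ge1$ be increasing and unbounded, and put $w_k(z)=|z|(z/|z|)^k$ for $z\in\mathbb C$ and $k\ge1$. The polynomial $z^k(1+z)$ has one nonzero critical point $c_k$, which is real. Precompose it with a homeomorphism of the plane which fixes $0$ and $c_k$ and is a diffeomorphism elsewhere. This can be done so that the result $g_k$ equals $w_k$ near $0$, equals $w_{k+1}$ near $\infty$, and is a translate of $w_2$ near $c_k$. Then $Dg_k$ and its inverse are bounded, so $g_k\times\mathrm{id}$ is quasiregular on $\mathbb C\times\R^{n-2}$. Choose $0=r_0<a_1\ll r_1\ll a_2\ll\cdots$ and put
\[
g(z)=a_kg_k(z/a_k)\quad\text{for }r_{k-1}\le|z|\le r_k .
\]
The pieces match because $w_k$ is homogeneous of degree one. If the radii grow fast enough, $F=g\times\mathrm{id}$ satisfies $|DF(x)|^n\le C\Phi(|x|)J_F(x)$. It has infinite degree, yet its branch set lies in a hyperplane.

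Poles cannot be allowed in Corollary \ref{cor:singularity}. A piecewise linear branched cover $\mathbb S^{n-1}\times\mathbb S^1\to\mathbb S^n$, which exists by \cite{Alexander}, lifts to a quasimeromorphic mapping of $\R^n\setminus\{0\}$ with $f(2x)=f(x)$. Its branch set is porous and the origin is an essential singularity. For such mappings it is the equidistribution of values, as in Theorem \ref{thm:values}, that survives.

Two questions discussed in \cite{KLT}, those of Vuorinen and of Heinonen and Rickman, have recently been treated in \cite{Zhong} and \cite{Cui}, respectively. Our results concern the metric side of Heinonen's problem. They do not decide whether a quasiregular mapping in $\R^3$ can have a nonempty zero-dimensional branch set. They also give no numerical value for $p_0(n,K)$, because Lemma \ref{lem:compact} is proved by compactness.

\end{document}
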